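# Integer programs with two nonzeros per row in time quasi-polynomial in the largest subdeterminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fiorini, Joret, Weltge and Yuditsky showed that integer programs with at most two nonzeros per row, and with all subdeterminants at most $\Delta$ in absolute value, can be solved in time $n^{f(\Delta)}$. Their function $f$ is enormous and comes from the graph minor structure theorem. We reduce the exponent of $n$ to $O(\log\Delta\log\log\Delta)$, with a total running time that is quasi-polynomial in $n$ and $\Delta$ jointly. For the weighted stable set problem in graphs without $k+1$ disjoint odd cycles we obtain time $n^{O(k\log k)}$. The proof uses no graph minor theory. We also extend the tractable class by allowing a bounded number of arbitrary columns.

## 1. Introduction

We consider integer programs

$$\min\{c^\top x : Ax\ge b,\ x\in\mathbb Z^n\}\tag{IP}$$

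with integer data, $m$ rows and $n\ge2$ variables. The matrix $A$ is *totally $\Delta$-modular* if every square submatrix has determinant at most $\Delta$ in absolute value. The *odd cycle packing number* $\operatorname{ocp}(G)$ of a graph $G$ is the largest number of vertex-disjoint odd cycles in $G$.

### Previous results

It is conjectured that (IP) is polynomially solvable for every fixed $\Delta$. This is known for $\Delta\le2$ (Artmann, Weismantel and Zenklusen [2]) and open for $\Delta\ge3$; see [8].

Fiorini, Joret, Weltge and Yuditsky [9] proved the conjecture for matrices with at most two nonzeros in each row, or in each column. Their main step is an $n^{f(k)}$ algorithm for weighted stable set when $\operatorname{ocp}(G)\le k$, a problem raised by Bock, Faenza, Moldenhauer and Ruiz-Vargas [3]. The function $f$ is enormous. The first step of their algorithm already enumerates vertex sets of size $s^{10^7s^{26}}$, where $s=\Theta(k\sqrt{\log k})$.

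Later work has enlarged the tractable class. Kober [13] allows a constant number of extra rows and columns, provided the whole matrix is totally $\Delta$-modular. Choi, Gorsky, Kim, McFarland and Wiederrecht [5] and McFarland [18] treat tree decompositions into pieces of bounded subdeterminants. Related classes are treated in [1, 10].

To my knowledge, no better exponent has been given for the original problem. For instance, [5] uses [9] as a black box and states the running time as $n^{f(k)}$ for a computable $f$. Polynomial bounds for the structure theorem are now known [11], but they have very high degree.

### New results

Throughout, $\Delta\ge4$ is a given upper bound, $\log$ has base 2, and all constants in $O(\cdot)$ are absolute. All algorithms are deterministic. An *operation* is an arithmetic operation, a comparison or a rounding, performed on numbers of size polynomial in the input.

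**Theorem 1.** If $A$ is totally $\Delta$-modular and has at most two nonzeros per row, then (IP) can be solved with

$$m^{O(1)}\cdot\Delta^{O(\log\Delta)}\cdot n^{O(\log\Delta\,\log\log\Delta)}$$

operations. More generally, suppose $A$ is totally $\Delta$-modular and has at most two nonzeros per row after deleting $t$ given rows and $p$ given columns. Then the same bound holds with an extra factor $(n\Delta)^{O(t\Delta+p)}$.

**Theorem 2.** Let $k\ge1$. A maximum weight stable set in an $n$-vertex graph $G$ with $\operatorname{ocp}(G)\le k$ can be found with $n^{16k\ln k+O(k)}$ operations. The algorithm does not need to know $k$.

For fixed parameters, the number of operations is polynomial and independent of $b$, $c$ and the weights, as in [9, 13]. The new bounds also remain useful when the parameters grow:

- With two nonzeros per row, (IP) is solvable in quasi-polynomial time for $\Delta\le n^{O(1)}$, and even for $\Delta\le2^{(\log n)^{O(1)}}$.
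- Weighted stable set is solvable in time $2^{o(n)}$ whenever $\operatorname{ocp}(G)=o(n/\log^2n)$.

The next theorem enlarges the tractable class. Unlike [13], it places no condition on the extra columns, so the subdeterminants of $A$ may be arbitrarily large.

**Theorem 3.** Suppose that deleting $p$ given columns of $A$ leaves a totally $\Delta$-modular matrix with at most two nonzeros per row. Let $q=p+\lceil2\log\Delta\rceil$, and let $\ell$ be the binary input length. Then (IP) can be solved in time

$$2^{O(q^2\log q)}\cdot(m+n)^{O(\log\Delta\,\log\log\Delta)}\cdot\ell^{O(1)}.$$

For the column case of [9], the exponent can be made an absolute constant. This is a short deduction from a theorem of Lassota and Ligthart [15].

**Proposition 4.** If $A$ is totally $\Delta$-modular and has at most two nonzeros per column, then (IP) is fixed-parameter tractable in $\Delta$.

Fixed-parameter tractability in the row case, asked in [9], is not settled here.

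### Method

After solving the linear relaxation, the task is to minimize the cost of the inequalities that are left slack. This viewpoint comes from [6, 9]. Every odd cycle contains a slack edge, so a fractional packing of odd cycles gives a lower bound on the optimum.

Our main technical result, Theorem 5, shows that this bound is within a factor $O(\log k)$ of the optimum. By averaging, an optimal solution has only $O(\log k)$ slack edges on some cycle of the packing. Guessing these edges fixes every variable on that cycle and lowers $k$ by one.

The averaging step is analogous to Karger's use of tree packings for minimum cuts [12]. The proof of Theorem 5 adapts the random-order technique of Călinescu, Karloff and Rabani [4] so that all inequalities are preserved.

## 2. Preliminaries

Call a matrix $A$ *bidirected* if its entries lie in $\{0,\pm1\}$ and every row has at most two nonzeros. Its graph $G(A)$ has the set $V$ of columns as vertices, and one edge $e=uv$ for each row $a_e$ with nonzeros in two columns $u,v$.

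The edge $e$ is *odd* if $a_ex=\pm(x_u+x_v)$, and *even* if $a_ex=\pm(x_u-x_v)$. A walk is odd if it traverses odd edges an odd number of times, and even otherwise. Two parallel edges count as a cycle.

Let $\operatorname{ocp}(A)$ be the largest number of vertex-disjoint odd cycles in $G(A)$. For the stable set system $-x_u-x_v\ge-1$, $0\le x\le1$ of a graph $G$, this equals $\operatorname{ocp}(G)$.

We use four standard facts about bidirected matrices.

**(F1)** Every odd closed walk contains an odd cycle among its edges.

**(F2)** A set of edges contains no odd cycle if and only if some $\sigma\in\{\pm1\}^V$ satisfies $a_e\sigma=0$ for every edge $e$ in the set. Indeed, these equations say that $\sigma$ changes sign exactly across the odd edges.

**(F3)** The square submatrix of an odd cycle has determinant $\pm2$. Disjoint cycles give a block diagonal submatrix, so $\operatorname{ocp}(A)\le\log\Delta$ if $A$ is totally $\Delta$-modular.

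**(F4)** For integral $b$, every vertex of $\{x:Ax\ge b\}$ is half-integral. Indeed, the tight rows have full column rank. By (F2), each component of the graph of tight edges therefore contains an odd cycle or a variable with a tight one-variable row. This gives a half-integral coordinate in the component, and half-integrality propagates along tight edges.

We also use two classical theorems.

**(T1)** (Tardos [21].) A linear program can be solved with a number of operations polynomial in the size of its constraint matrix. If its feasible region is a nonempty polytope, an optimal vertex can be found within this bound.

**(T2)** (Cook, Gerards, Schrijver and Tardos [7].) Suppose $A$ is totally $\Delta$-modular, (IP) is feasible, and $\bar x$ is optimal for its linear relaxation. Then (IP) has an optimal solution $x$ with $\|x-\bar x\|_\infty\le n\Delta$.

If the relaxation is unbounded, then (IP) is unbounded or infeasible, and solving it with $c=0$ decides which. We may therefore assume that a feasible relaxation has an optimal solution.

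## 3. The rounding theorem

In this section $A$ is bidirected, every row has exactly two nonzeros, and $\operatorname{ocp}(A)\le k$ with $k\ge1$. Let $H_N=1+\frac12+\dots+\frac1N$, and put

$$K(k)=16H_{16k}\le16\ln k+61.$$

For a vector $y$ indexed by the edges and a cycle $C$, write $y(C)=\sum_{e\in C}y_e$.

**Theorem 5.** Let $\bar z\in\mathbb R^V$ and $y=A\bar z$. Suppose that $y\ge0$ and that $y(C)\ge1$ for every odd cycle $C$. Then there is a random vector $z\in\{\pm\frac12\}^V$ that always satisfies $Az\ge0$ and has

$$\mathbb E[a_ez]\le K(k)\,y_e\qquad\text{for every edge }e.$$

We regard $y$ as a length function on the edges. The two *terms* of an edge $e=uv$ at a vector $z$ are $a_{eu}z_u$ and $a_{ev}z_v$.

A *partial solution* is a vector $z\in\{0,\pm\frac12\}^V$ with $Az\ge0$. It has the following property.

> $(\ast)$ If an edge $e$ has an end in the support of $z$, then one of its terms equals $+\frac12$. Hence $a_ez\ge0$ remains true however the zeros of $z$ are replaced by $\pm\frac12$. If moreover $a_ez=0$, then both ends of $e$ are in the support, so this equality also remains true.

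The first lemma turns several fractional solutions into one partial solution.

**Lemma 6.** Let $\delta>0$, and let $g^1,\dots,g^N\in\mathbb R^V$ satisfy $0\le Ag^j\le2y$. There is a random partial solution $z$ whose support always contains every $v$ with $\max_j|g^j_v|\ge\delta$, and such that

$$\Pr[a_ez\ne0]\le 2H_N\,y_e/\delta\qquad\text{for every edge }e.$$

*Proof.* Choose $\theta$ uniformly in $(0,\delta)$. Independently, put the indices $1,\dots,N$ in uniformly random order. For each $v$, take the first index $j$ in this order with $|g^j_v|>\theta$, and set $z_v=\frac12\operatorname{sign}(g^j_v)$. If there is no such index, set $z_v=0$. The claim about the support is immediate.

Fix an edge $e=uv$, and let $\alpha_j\ge\beta_j$ be its two terms at $g^j$. Then $0\le\alpha_j+\beta_j\le2y_e$, and in particular $\alpha_j\ge|\beta_j|$.

If $\alpha_j\le\theta$ for all $j$, then $z_u=z_v=0$. Otherwise let $j$ be the first index with $\alpha_j>\theta$. No earlier index determines $z_u$ or $z_v$. So the end of $e$ corresponding to $\alpha_j$ has term $+\frac12$ at $z$, and $a_ez\ge0$. This shows that $z$ is a partial solution. If also $\beta_j<-\theta$, then the other term is $-\frac12$ and $a_ez=0$.

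Thus $a_ez\ne0$ requires an index $j$ such that

1. $-\beta_j\le\theta<\alpha_j$, and
2. $j$ comes first among the indices $i$ with $\alpha_i>\theta$.

Renumber so that $\alpha_1\ge\dots\ge\alpha_N$. For a given $j$, the first event has probability at most $(\alpha_j+\beta_j)/\delta\le2y_e/\delta$. Given any $\theta<\alpha_j$, the second event requires $j$ to precede $1,\dots,j-1$, which has probability $1/j$. Summing over $j$ proves the lemma. ∎

The second lemma handles the odd cycles of one length scale. It is the only part of the rounding that uses the packing number.

**Lemma 7.** Suppose every odd cycle has length at least $L>0$. There is a random partial solution $z$ whose support always meets every odd cycle of length less than $2L$, and such that

$$\Pr[a_ez\ne0]\le 8H_{16k}\,y_e/L\qquad\text{for every edge }e.$$

*Proof.* Take a maximal family of vertex-disjoint odd cycles of length less than $2L$, and let $U$ be the set of their vertices. The family has at most $k$ members. By maximality, it suffices to ensure that the support of $z$ contains $U$. If $U=\emptyset$, take $z=0$.

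Walk once around each cycle of the family. Group its vertices according to which of the eight intervals $[iL/4,(i+1)L/4)$, $0\le i\le7$, contains the distance walked so far. Pick one vertex from each nonempty group. This gives a set $S$ with $|S|\le8k$ such that every vertex of $U$ is joined to a vertex of $S$ by a walk of length at most $L/4$.

Fix $s\in S$. For $i\in\{0,1\}$, let $d_i(v)$ be the minimum of $L$ and the lengths of all $s$–$v$ walks of parity $i$. Define

$$\varphi^s_v=\tfrac12\bigl(d_1(v)-d_0(v)\bigr).$$

For an even edge $e=uv$ we have $|d_i(u)-d_i(v)|\le y_e$ for both $i$, so $|\varphi^s_u-\varphi^s_v|\le y_e$. For an odd edge we have $|d_i(u)-d_{1-i}(v)|\le y_e$, so $|\varphi^s_u+\varphi^s_v|\le y_e$. In both cases $|a_e\varphi^s|\le y_e$. Since $A\bar z=y$, it follows that

$$0\le A(\bar z\pm\varphi^s)\le2y.$$

An even and an odd $s$–$v$ walk together form an odd closed walk. By (F1), $d_0(v)+d_1(v)\ge L$. Now suppose $v$ is within distance $L/4$ of $s$. Then one of $d_0(v),d_1(v)$ is at most $L/4$ and the other is at least $3L/4$. Hence

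$$\max\bigl(|\bar z_v+\varphi^s_v|,\ |\bar z_v-\varphi^s_v|\bigr)\ge|\varphi^s_v|\ge L/4.$$

Apply Lemma 6 with $\delta=L/4$ to the at most $16k$ vectors $\bar z\pm\varphi^s$, $s\in S$. ∎

*Proof of Theorem 5.* Write $G=G(A)$. We construct sets $V=V_0\supseteq V_1\supseteq\cdots$ such that every odd cycle of $G[V_i]$ has length at least $2^i$. This holds for $i=0$ by hypothesis.

In round $i$, apply Lemma 7 with $L=2^i$ to the submatrix of $G[V_i]$ and the restriction of $\bar z$ to $V_i$. Call the resulting partial solution $z^i$. Give the vertices in its support their values permanently, and let $V_{i+1}$ consist of the other vertices of $V_i$. Lemma 7 shows that the invariant is preserved.

Once $2^i>\sum_ey_e$, the graph $G[V_i]$ has no odd cycle. By (F2), we can give its vertices values $\pm\frac12$ so that $a_ez=0$ on all its edges. This completes the definition of $z$.

For any other edge $e$, consider the first round $i$ in which an end of $e$ receives a value. Both ends lie in $V_i$. By $(\ast)$, we have $a_ez\ge0$, with equality unless $a_ez^i\ne0$. Since $a_ez\in\{0,1\}$, a union bound over the rounds gives

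$$\mathbb E[a_ez]\le\sum_{i\ge0}\frac{8H_{16k}\,y_e}{2^i}=K(k)\,y_e.$$

This proves the theorem. ∎

The rounding is used only in the analysis. The algorithm below is deterministic.

## 4. The exact algorithm for bidirected matrices

**Theorem 8.** Let $A$ be bidirected with $\operatorname{ocp}(A)\le k$, where $k\ge1$. Suppose that $Ax\ge b$ includes a lower and an upper bound for every variable. Then (IP) can be solved with $m^{O(1)}n^{16k\ln k+O(k)}$ operations, without knowledge of $k$.

Theorem 2 is the special case of the stable set system.

### 4.1 Reduction to a sign problem

Let $x^0$ be an optimal vertex of the relaxation. By (F4) it is half-integral. Let $F$ be the set of its non-integral coordinates. Since $b$ is integral, each row that is tight at $x^0$ has either two nonzeros in $F$ or none.

Let $A_0$ consist of the tight rows with two nonzeros in $F$, restricted to the columns $F$. Let $c_0$ be the restriction of $c$ to $F$. Consider

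$$\mathrm{OPT}=\min\{c_0^\top z : A_0z\ge0,\ z\in\{\pm\tfrac12\}^F\}.\tag{S}$$

We extend vectors on $F$ by zeros when convenient. The next lemma is a version of the proximity result in [9, Section 3], which builds on Nemhauser and Trotter [19].

**Lemma 9.**

1. $c_0=A_0^\top\lambda$ for some $\lambda\ge0$.
2. If $z$ is feasible for (S), then $x^0+z$ is feasible for (IP).
3. If $x$ is feasible for (IP), then some $z$ feasible for (S) satisfies $c^\top(x^0+z)\le c^\top x$.

*Proof.* By LP duality, $c$ is a nonnegative combination of the tight rows. Restricting this combination to $F$ gives the first claim.

For the second claim, $x^0+z$ is integral and satisfies the tight rows. A non-tight row with $j$ nonzeros in $F$ has slack at least $j/2$ at $x^0$. Adding $z$ changes its value by at most $j/2$.

For the third claim, let $h=x-x^0$ and set $z_v=\frac12\operatorname{sign}(h_v)$ for $v\in F$. Every tight row satisfies $a_eh\ge0$. Both of the maps

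$$\xi\mapsto\tfrac12\operatorname{sign}(\xi),\qquad \xi\mapsto\xi-\tfrac12\operatorname{sign}(\xi)$$

are odd and nondecreasing on $\frac12+\mathbb Z$. They therefore preserve inequalities of the form $\pm\xi\pm\xi'\ge0$. So $a_ez\ge0$ and $a_e(h-z)\ge0$ for every tight row supported in $F$.

These two inequalities also hold for the other tight rows, since there $a_ez=0$. Hence $z$ is feasible for (S), and $c^\top(h-z)\ge0$. ∎

For $z$ feasible in (S), call an edge $e$ of $G(A_0)$ *slack* if $a_ez=1$. All other edges have $a_ez=0$. By (F2), every odd cycle of $G(A_0)$ contains a slack edge.

### 4.2 Packing odd cycles

Let $C$ range over the odd cycles of $G(A_0)$, and consider the linear program in variables $\lambda,\mu$

$$\tau=\max\Bigl\{\sum_C\mu_C\ :\ A_0^\top\lambda=c_0,\quad \mu\ge0,\quad \sum_{C\ni e}\mu_C\le\lambda_e\ \text{ for all }e\Bigr\}.\tag{D}$$

It is feasible by Lemma 9(1), and every feasible solution has $\lambda\ge0$.

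**Lemma 10.** If $\tau=\infty$, then (S) is infeasible. Otherwise (S) is feasible and

$$\tau\le\mathrm{OPT}\le K(k)\,\tau.$$

If $0<\tau<\infty$, let $(\lambda,\mu)$ be optimal for (D) and $z^*$ optimal for (S). Then $z^*$ has at most $\mathrm{OPT}/\tau$ slack edges on some cycle $C$ with $\mu_C>0$.

*Proof.* The program (D) is the dual of

$$\min\{c_0^\top\bar z : A_0\bar z\ge0,\ (A_0\bar z)(C)\ge1\text{ for all odd cycles }C\}.$$

Here $\mu_C$ is the multiplier of the constraint for $C$, and $\lambda_e-\sum_{C\ni e}\mu_C$ is the multiplier of $a_e\bar z\ge0$. This linear program is a relaxation of (S). Weak duality gives the first statement and $\tau\le\mathrm{OPT}$.

If $\tau<\infty$, the relaxation has an optimal solution $\bar z$ of value $\tau$. Apply Theorem 5 to $A_0$ and $\bar z$. With $\lambda$ as in Lemma 9(1), the resulting random feasible solution $z$ of (S) satisfies

$$\mathbb E[c_0^\top z]=\lambda^\top\mathbb E[A_0z]\le K(k)\,\lambda^\top A_0\bar z=K(k)\,\tau.$$

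Finally, for optimal $(\lambda,\mu)$ and $z^*$,

$$\mathrm{OPT}=\lambda^\top A_0z^*\ge\sum_C\mu_C\,(A_0z^*)(C).$$

The quantity $(A_0z^*)(C)$ counts the slack edges on $C$, and $\sum_C\mu_C=\tau$. The last statement follows by averaging. ∎

**Lemma 11.** With polynomially many operations, we can either detect $\tau=\infty$ or find an optimal solution of (D) that uses at most $4|F||E|$ cycles. Here $E$ is the edge set of $G(A_0)$.

*Proof.* We use the standard double cover, a digraph on $F\times\mathbb Z_2$. An edge $e=uv$ of parity $\pi$ gives the four arcs $(u,i)\to(v,i+\pi)$ and $(v,i)\to(u,i+\pi)$, for $i\in\mathbb Z_2$.

Form a linear program with variables $\lambda$ and, for each $s\in F$, a flow of value $\nu_s\ge0$ from $(s,0)$ to $(s,1)$. Require that $A_0^\top\lambda=c_0$. Require also that, for each $e$, the flow on its four arcs, summed over all $s$, is at most $\lambda_e$. Maximize $\sum_s\nu_s$. The constraint matrix has polynomial size and entries in $\{0,\pm1\}$, so (T1) applies.

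A solution of (D) gives flows of the same total value: route $\mu_C$ units along the lift of $C$ that starts at $(s,0)$, for one vertex $s$ of $C$.

Conversely, decompose each flow into at most $4|E|$ paths and a circulation, and discard the circulation. Each path projects to an odd closed walk. Replace it by an odd cycle among its edges, using (F1). This gives a solution of (D) of the same value. ∎

### 4.3 The algorithm

1. Remove zero rows, reporting infeasibility if one is violated. If no variables remain, return the empty solution. Among rows with the same left-hand side keep only the strongest. At most $2n^2$ rows remain.
2. Compute $x^0$ and solve (D) by Lemma 11. Report infeasibility if the relaxation is infeasible or $\tau=\infty$.
3. If $\tau=0$, find $z\in\{\pm\frac12\}^F$ with $A_0z\ge0$ and with $a_ez=0$ whenever $\lambda_e>0$. Return $x^0+z$.
4. If $\tau>0$, perform rounds $r=1,2,\dots$ as follows.
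   - For every cycle $C$ with $\mu_C>0$, list all $z\in\{\pm\frac12\}^{V(C)}$ that satisfy $a_ez\ge0$ on the edges of $C$ and leave exactly $r$ of them slack.
   - For each such $C$ and $z$, substitute $x_v=x^0_v+z_v$ for $v\in V(C)$ in (IP), and solve the remaining program recursively.
   - At the end of the round, if the best solution $x$ found so far satisfies $c^\top(x-x^0)<(r+1)\tau$, return it.

*Proof of Theorem 8.* We prove correctness by induction on the number of variables. Step 2 is justified by Lemmas 9 and 10. If the algorithm continues, the optimal value of (IP) is $c^\top x^0+\mathrm{OPT}$.

In Step 3, Lemma 10 gives $\mathrm{OPT}=0$. Since $c_0^\top z=\lambda^\top A_0z$, the vectors sought are exactly the optimal solutions of (S). Each condition involves two Boolean variables, so finding such a vector is a 2-SAT problem.

In Step 4, put $r^*=\lfloor\mathrm{OPT}/\tau\rfloor$. By Lemma 10, $1\le r^*\le K(k)$. The algorithm cannot stop in a round $r<r^*$, since then $(r+1)\tau\le\mathrm{OPT}$.

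By Lemma 10 again, an optimal $z^*$ has between $1$ and $r^*$ slack edges on some cycle $C$ with $\mu_C>0$. Its restriction to $C$ is therefore tried by round $r^*$, and that call yields an optimal solution of (IP). Since $\mathrm{OPT}<(r^*+1)\tau$, the algorithm returns an optimal solution at the end of round $r^*$.

It remains to count the calls. A nonempty set of slack edges determines $z$ on $C$: both terms of a slack edge equal $+\frac12$, and the values propagate along the other edges. There are at most $n^{K(k)}$ nonempty sets of at most $K(k)$ edges of $C$. By Lemma 11 there are at most $8n^3$ cycles. So a call with packing number at most $k$ makes at most $8n^{K(k)+3}$ recursive calls.

Each recursive call deletes the vertices of an odd cycle, so its packing number is at most $k-1$. A call with packing number zero makes no recursive calls. The total number of calls is therefore at most

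$$(k+1)\prod_{j=1}^k8n^{K(j)+3}\le n^{16k\ln k+O(k)}.$$

Creating and processing a call takes polynomially many operations. All substituted values lie within the variable bounds, so the numbers keep polynomial size. ∎

## 5. Proof of Theorem 1

The following is a variant of a triangular submatrix argument from [9].

**Lemma 12.** Let $A$ be totally $\Delta$-modular with at most two nonzeros per row. Then at most $2\log\Delta$ columns contain an entry of absolute value at least $2$.

*Proof.* Let $J$ be the set of these columns. For each $j\in J$ choose a row $\rho(j)$ with $|A_{\rho(j),j}|\ge2$. Draw an arc $j\to j'$ if row $\rho(j)$ has a second nonzero and it lies in column $j'\in J$.

All outdegrees are at most one, so the directed cycles are vertex-disjoint. Each has length at least two. Deleting one vertex from each leaves an acyclic set $J'$ with $|J'|\ge|J|/2$.

The rows $\rho(j)$, $j\in J'$, are distinct, since a repeated row would give a directed 2-cycle. In a topological order, these rows and the columns $J'$ form a triangular matrix whose diagonal entries have absolute value at least $2$. Hence $2^{|J'|}\le\Delta$. ∎

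Solve the relaxation by (T1). By (T2), we can add bounds that restrict each variable to at most $D=2n\Delta+1$ consecutive integers. Adding bounds preserves total $\Delta$-modularity.

Enumerate the values of the $p$ extra variables. Also enumerate the values of the variables given by Lemma 12, applied to the matrix without the extra rows and columns. This produces at most $D^{p+2\log\Delta}$ problems of the form

$$\min\{c^\top x : A'x\ge b',\ Wx\ge b'',\ x\in\mathbb Z^V\}.$$

Here $A'$ is bidirected and includes the bounds, $W$ has $t$ rows, and $A'$ and $W$ together form a totally $\Delta$-modular matrix. By (F3), $\operatorname{ocp}(A')\le\log\Delta$. If $t=0$, Theorem 8 finishes the proof.

For $t\ge1$ we use a dynamic program, in the spirit of [1, 13]. Call a variable a *terminal* if its column in $W$ is nonzero. Let $G=G(A')$, and let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$.

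**Lemma 13.** If $G[X]$ is connected, then $N(X)$ contains at most $4t\Delta$ terminals.

*Proof.* Take a spanning tree of $G[X]$, and attach each terminal in $N(X)$ to it as a leaf. Call the resulting tree $T$. By (F2), choose $\sigma\in\{\pm1\}^{V(T)}$ with $a_e\sigma=0$ on all edges of $T$.

Let $T'$ be a subtree and $w$ a row of $W$. The square submatrix with rows $E(T')\cup\{w\}$ and columns $V(T')$ has determinant

$$\pm\sum_{v\in V(T')}w_v\sigma_v.$$

Indeed, the determinant is linear in $w$. It vanishes on the span of the tree rows, which is the hyperplane orthogonal to $\sigma|_{V(T')}$. It equals $\pm1$ when $w$ is a unit vector.

Suppose $N(X)$ contains more than $4t\Delta$ terminals. Then there are a row $w$ and a set $Q$ of more than $2\Delta$ of these terminals on which the numbers $w_v\sigma_v$ are nonzero and have the same sign. The sums for the subtrees on $X$ and on $X\cup Q$ differ by more than $2\Delta$. But both lie in $[-\Delta,\Delta]$, a contradiction. ∎

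Build sets $\emptyset=X_0\subset X_1\subset\dots\subset X_r=V$ as follows. Choose $v_i\in N(X_{i-1})$ if this set is nonempty, and otherwise choose any $v_i\notin X_{i-1}$. Let $Y_i$ be the set of vertices reachable from $v_i$ in $G-X_{i-1}$ by a path with no terminal except possibly $v_i$. Put $X_i=X_{i-1}\cup Y_i$.

By induction, $N(X_i)$ consists of terminals, and $X_i$ is the union of one connected set and some whole components of $G$. Lemma 13 gives $|N(X_i)|\le4t\Delta$. Also $N(X_{i-1})\subseteq\{v_i\}\cup N(X_i)$.

A *state* at stage $i$ specifies the values of the variables in $N(X_i)$ and the vector $\sum_{v\in X_i}W_vx_v\in\mathbb Z^t$, where $W_v$ is column $v$ of $W$. There are at most $D^{4t\Delta}(n\Delta D)^t$ states. For each state we store a cheapest consistent assignment to $X_i$ that satisfies all rows of $A'$ involving $X_i$, if one exists.

To pass from stage $i-1$ to stage $i$, take each old state and extend its values to $\{v_i\}\cup N(X_i)$ in all ways. This determines the new state, because $Y_i\setminus\{v_i\}$ contains no terminal.

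For the same reason, $Y_i\setminus\{v_i\}$ is disjoint from $N(X_{i-1})$. Its variables thus occur in no row of $A'$ involving $X_{i-1}$. The rows of $A'$ that involve $Y_i$ but not $X_{i-1}$ have all their variables in $Y_i\cup N(X_i)$. So one application of Theorem 8 to these rows finds the best values on $Y_i\setminus\{v_i\}$, or shows that none are feasible.

At the last stage, choose the cheapest state with $Wx\ge b''$. In total Theorem 8 is applied $(n\Delta)^{O(t\Delta)}$ times per problem, always with packing number at most $\log\Delta$. This proves Theorem 1. ∎

## 6. Arbitrary columns: proof of Theorem 3

We follow the periodic convexity approach of [14, 15, 16], which requires two known results.

**(T3)** (Koutecký, Lassota and Ligthart [14, Lemma 1].) Suppose $h:\mathbb Z^q\to\mathbb R$ satisfies $2h(v)\le h(v-w)+h(v+w)$ for all $v,w\in\mathbb Z^q$. Then $v\mapsto h(2qv)$ agrees on $\mathbb Z^q$ with a convex function.

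**(T4)** (Veselov, Gribanov, Zolotykh and Chirkov [22].) A function that agrees on $\mathbb Z^q$ with a convex function can be minimized over the integer points of a ball of radius $\rho\ge2$ using $2^{O(q^2\log q)}(\log\rho)^{O(1)}$ bit operations and comparisons of function values.

Move the columns from Lemma 12 to the extra columns, and pad with zero columns of zero cost if needed. The problem becomes

$$\min\{c^\top x+d^\top u : A'x+Bu\ge b,\ x\in\mathbb Z^V,\ u\in\mathbb Z^q\},$$

where $A'$ is bidirected and $\operatorname{ocp}(A')\le\log\Delta$.

By the standard bounds on solution size [20, Section 17.1], we can compute an integer $R\ge1$ of polynomial bit length such that some optimal solution, if one exists, has all entries in $[-R,R]$. Put $\Lambda=16q^2R(\|c\|_1+\|d\|_1)+1$. For $u\in\mathbb Z^q$ define

$$f(u)=d^\top u+\min_{x\in\mathbb Z^V,\ \|x\|_\infty\le R}\Bigl(c^\top x+\Lambda\sum_e\max\{0,(b-A'x-Bu)_e\}\Bigr).$$

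**Evaluating $f$.** For fixed $u$, write row $e$ as $\alpha x_v+\alpha'x_w\ge\beta$, reading missing terms as zero. Introduce an integer variable $s_e$ with $|s_e|\le|\beta|+R$. Replace the row by

$$\alpha x_v+s_e\ge\beta,\qquad s_e-\alpha'x_w\ge0,$$

and add $\Lambda(s_e-\alpha'x_w)$ to the objective. The best choice is $s_e=\max\{\beta-\alpha x_v,\alpha'x_w\}$, which gives exactly the required penalty.

In the graph, this subdivides each edge into a path of the same parity and may add isolated vertices. The packing number is unchanged. So Theorem 8 computes $f(u)$ and a minimizing $x$ with $(m+n)^{O(\log\Delta\log\log\Delta)}$ operations.

**Lemma 14.** If $u\equiv u'\pmod4$, then $2f\bigl(\frac{u+u'}2\bigr)\le f(u)+f(u')$.

*Proof.* Let $x$ and $x'$ attain the minima for $u$ and $u'$. Set $\sigma_v=0$ if $x_v-x'_v$ is even. Otherwise choose $\sigma_v\in\{\pm1\}$ with $\sigma_v\equiv x_v-x'_v\pmod4$. The vectors $x^\pm=(x+x'\pm\sigma)/2$ are integral, lie in $[-R,R]^V$, and sum to $x+x'$.

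Let $\eta,\eta',\eta^\pm$ be the values of $b-A'x-Bu$ at $(x,u)$, $(x',u')$ and $(x^\pm,\frac{u+u'}2)$, respectively. Then

$$\eta^++\eta^-=\eta+\eta',\qquad \eta^+-\eta^-=-A'\sigma,\qquad \eta-\eta'\equiv-A'(x-x')\pmod4.$$

Fix a row $e$, and count its nonzeros in the support of $\sigma$.

- If there are none, then $\eta^+_e=\eta^-_e$.
- If there is one, then $|\eta^+_e-\eta^-_e|=1$ and $\eta_e-\eta'_e$ is odd.
- If there are two, then $\eta^+_e-\eta^-_e\in\{0,\pm2\}$, and this number is congruent to $\eta_e-\eta'_e$ modulo $4$.

In every case $|\eta^+_e-\eta^-_e|\le|\eta_e-\eta'_e|$. The two pairs have the same sum, and $\xi\mapsto\max\{0,\xi\}$ is convex. So the total penalty of $x^+$ and $x^-$ is at most that of $x$ and $x'$. The total linear cost is unchanged. ∎

By Lemma 14, the function $v\mapsto f(r+2v)$ satisfies the hypothesis of (T3) for every $r\in\mathbb Z^q$. Hence $v\mapsto f(r+4qv)$ agrees on $\mathbb Z^q$ with a convex function.

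For each $r\in\{0,\dots,4q-1\}^q$, minimize this function over the integer points with $\|v\|_2\le qR$, using (T4). Keep the best result.

The points $u=r+4qv$ in these domains include all integer points of $[-R,R]^q$, and they all satisfy $\|u\|_\infty\le8q^2R$. On this range, $\Lambda$ exceeds any difference between two values of $c^\top x+d^\top u$. So if the program is feasible, the best result has zero penalty and is optimal. If the best result has positive penalty, the program is infeasible.

We use $2^{O(q^2\log q)}\ell^{O(1)}$ evaluations of $f$, which proves Theorem 3. ∎

## 7. Two nonzeros per column: proof of Proposition 4

Lassota and Ligthart [15] prove that integer programs with equality constraints and variable bounds are fixed-parameter tractable in the number of columns of $\ell_1$-norm greater than $2$.

Let $I$ be the set of rows containing an entry of absolute value at least $2$. Lemma 12, applied to $A^\top$, gives $|I|\le2\log\Delta$. For each $i\in I$ and each integer $a$ with $1\le|a|\le\Delta$, introduce an integer variable $s_{i,a}$ and the equation

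$$\sum_{j:\,A_{ij}=a}x_j-s_{i,a}=0.$$

Replace row $i$ by $\sum_aa\,s_{i,a}\ge b_i$. Add slack variables to obtain equations, and derive bounds on all variables from (T2).

Every original column now has at most two nonzeros, each equal to $\pm1$. Every slack column has norm $1$. Only the at most $4\Delta\log\Delta$ columns of the variables $s_{i,a}$ can have norm greater than $2$, so [15] applies. ∎

## 8. How far the bounds can be improved

**The order of $K(k)$ is optimal.** The non-bipartite 18-regular Ramanujan graphs of [17] have girth $g=\Omega(\log n)$ and no stable set larger than $0.46n$. Let $A$ be the negative of the edge-vertex incidence matrix of such a graph. The constant vector $\bar z_v=-1/(2g)$ satisfies the hypothesis of Theorem 5 with $y_e=1/g$.

If $z\in\{\pm\frac12\}^V$ and $Az\ge0$, then the positive entries of $z$ form a stable set. So at least $8\%$ of the edges are slack. Any valid factor in Theorem 5 is therefore $\Omega(\log n)$ on these graphs, which have packing number at most $n$. An exponent $O(k)$ in Theorem 2 thus cannot be obtained by improving $K(k)$ alone.

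**The running time is nearly optimal for large $k$.** Under the Exponential Time Hypothesis (ETH), stable set has no $2^{o(n)}$ algorithm. Since $\operatorname{ocp}(G)\le n/3$, it has no $2^{o(k)}n^{O(1)}$ algorithm either. Theorem 2 gives $2^{O(k\log k\log n)}$.

**The threshold for NP-hardness.** For every fixed $\varepsilon>0$, padding a stable set instance with isolated vertices shows that (IP) with two nonzeros per row is NP-hard for $\Delta\le2^{n^\varepsilon}$; compare [3]. For $\Delta\le2^{n^{o(1)}}$, Theorem 1 solves it in time $2^{n^{o(1)}}$ times a polynomial in the input length. Under ETH it is therefore not NP-hard in this range, so the padding bound is best possible.
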